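\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Fast and Optimal Compressive Sensing using\\ Cascaded Structurally Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A structurally random matrix (SRM) flips the signs of a signal at random, applies a fast orthonormal transform and keeps $M$ of the $N$ coefficients. We prove that performing the first two operations six times before subsampling gives the guarantees of a Gaussian matrix, up to a constant factor. In any fixed orthonormal basis and for every $K$, all $K$-sparse signals are recovered stably from $\mc O(K\log(eN/K))$ measurements. More generally, the norms on any fixed set of unit vectors with Gaussian width $\omega$ are preserved within $1\pm\varepsilon$ by $\mc O(\varepsilon^{-2}(\omega^2+1))$ measurements. Sensing takes $\mc O(N\log N)$ operations. At this cost, restricted isometries with the optimal number of rows were previously known only for $K$ up to about $\sqrt N$. The bound for general sets answers a question of Sun and Xu.
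\end{abstract}

\section{Introduction}

\IEEEPARstart{C}{ompressed} sensing \cite{CRT,Donoho} recovers a signal $x=\Psi\alpha\in\R^N$ from $M\ll N$ measurements $y=\Phi x+n$. Here $\Psi$ is an orthonormal basis, $\alpha$ has about $K$ significant entries, and the noise satisfies $\|n\|_2\le\eta$. The standard decoder is
\begin{equation}\label{decoder}
\widehat\alpha\in\operatorname*{argmin}_{\beta}\|\beta\|_1\quad\text{s.t.}\quad\|y-\Phi\Psi\beta\|_2\le\eta .
\end{equation}
It succeeds for all signals at once if $\Phi\Psi$ has the following property with $k=2K$ and $\varepsilon=1/3$ \cite{Candes}.

\begin{dfn}
A matrix $G$ has the restricted isometry property (RIP) of order $k$ and level $\varepsilon$ if $|\|Gz\|_2^2-1|\le\varepsilon$ for every $k$-sparse unit vector $z$.
\end{dfn}

Gaussian matrices set the benchmark. The \emph{Gaussian width} of a set $\mc T$ of unit vectors is $\omega(\mc T)=\E\sup_{x\in\mc T}\langle g,x\rangle$, where $g$ is a standard Gaussian vector. With probability $1-\delta$, a normalized Gaussian matrix with $\mc O(\varepsilon^{-2}(\omega(\mc T)^2+\log(1/\delta)))$ rows preserves all norms on $\mc T$ within $1\pm\varepsilon$ \cite{Gordon}. For sparse signals this gives $M=\mc O(K\log(eN/K))$, and no matrix permits uniform $l_1$ recovery from a smaller order of measurements \cite{FPRU}. However, a Gaussian matrix needs $MN$ stored entries and as many operations.

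Do, Gan, Nguyen and Tran \cite{DGNT} proposed the structurally random matrix $\sqrt{N/M}\,DFR$ as a fast substitute. In it, $R$ flips signs at random, $F$ is a fast transform with blocks of size $B$, and $D$ subsamples. Their main result \cite[Theorem IV.2]{DGNT} gives exact recovery from
\begin{equation}\label{old}
M=\mc O\Big(\frac NB\,K\log\frac N\delta\Big)
\end{equation}
measurements. It concerns a single signal with fixed support and random signs, it has no noise, and it assumes $K>16\log(2N/\delta)$.

Later work on uniform guarantees for fast matrices either loses logarithmic factors or restricts the sparsity. For subsampled Fourier and Walsh--Hadamard transforms (WHT), the bounds of \cite{RV,Bourgain,HR} were recently improved by Burstein, Iosevich and Krause \cite{BIK} to $\mc O(K\log(2K)\log(eN/K))$ rows. For the WHT this order is necessary over a wide range of $K$ \cite{BLLMR}. Taking $\Psi=I$ then shows that a single SRM cannot match a Gaussian matrix. The constructions of \cite{AC,AL1,AR,JPSSS} have the optimal number of rows, but their $\mc O(N\log N)$-time guarantees stop at or before $K\approx\sqrt N$. The optimal recovery bound for random convolution \cite{MRW} has a similar restriction.

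For general sets, Sun and Xu \cite{SX} showed that three randomized WHTs followed by subsampling need at most
\begin{equation}\label{sx}
M=\mc O\Big(\varepsilon^{-2}\omega(\mc T)^2\log^2\frac e\delta\,\log^4\Big(e+\frac{\omega(\mc T)}{\varepsilon}\log\frac e\delta\Big)\Big)
\end{equation}
rows when $\mc T$ is symmetric. Their Question I asks whether embeddings built from the WHT can attain the Gaussian bound.

\section{Compressive Sensing with Cascaded Structurally Random Matrices}

\subsection{Overview}

We study the \emph{cascaded SRM}
\begin{equation}\label{cascade}
\Phi=\sqrt{\frac NM}\,DA,\qquad A=FR_6\,FR_5\,FR_4\,FR_3\,FR_2\,FR_1,
\end{equation}
where:
\begin{itemize}
\item $R_1,\dots,R_6$ are independent \emph{local randomizers}, that is, diagonal matrices with independent uniform $\pm1$ entries.
\item $F$ is a real orthonormal matrix with $|F_{ij}|\le\kappa/\sqrt N$. The normalized WHT has $\kappa=1$, and the discrete cosine transform (DCT) of any length has $\kappa\le\sqrt2$. Section~\ref{perf} also allows block-diagonal $F$.
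\item $D$ keeps a uniformly random set of exactly $M\le N$ coordinates, independently of the signs.
\end{itemize}
The sensor thus randomizes and transforms six times, and subsamples once. The decoder is \eqref{decoder}.

Our main result, Theorem~\ref{recovery}, replaces \eqref{old} by
\[
M=\mc O\Big(\frac NB\Big(K\log\frac{eN}K+\log\frac1\delta\Big)\Big)
\]
for $\delta$ in the range \eqref{range} below. It holds for every $K$ and for all signals simultaneously, and it covers noise and compressible signals. It follows from Theorem~\ref{width}, which for dense $F$ ($B=N$) replaces \eqref{sx} by the Gaussian bound.

Section~\ref{inc} proves that $A$ is as incoherent with a fixed finite set as a uniformly random rotation, even when the set is exponentially large. Section~\ref{perf} derives the sensing guarantees. Section~\ref{disc} discusses complexity, limitations and related work. The Appendix states the published results used in the proofs.

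\subsection{Notations}

Logarithms are natural. We write $\mc B_1,\mc B_2$ for the unit balls of $l_1$ and $l_2$, and $\mc I=[-N^{-1/2},N^{-1/2}]^N\subset\mc B_2$. Sums of sets are Minkowski sums, and $\dist$ is Euclidean distance. The vector $v_S$ equals $v$ on $S$ and zero elsewhere. The Euclidean projection onto $t\mc I$ is denoted by $\clip_t$. It acts entrywise, is $1$-Lipschitz, and enlarges neither the support nor the $l_2$ norm.

For a symmetric convex set $\mc Q$, let $H(\mc W,\mc Q)$ be the logarithm of the least number of translates of $\mc Q$ that cover $\mc W$. The centers can be taken in $\mc W$ if $\mc Q$ is replaced by $2\mc Q$.

The norm $\|v\|_{[k]}$ is the $l_2$ norm of the $k$ entries of $v$ that are largest in magnitude. The \emph{$k$-splitting} $v=v'+v''$ puts these entries in $v'$ and the others in $v''$, so
\[
\|v'\|_2=\|v\|_{[k]},\qquad\|v''\|_\infty\le\|v\|_{[k]}/\sqrt k .
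\]
Let $\mc K_k=\mc B_2\cap\sqrt k\,\mc B_1$. Taking a $1/2$-net of the unit sphere in each $k$-dimensional coordinate subspace gives a set $\mc Z_k$ of $k$-sparse unit vectors such that, for every seminorm,
\begin{equation}\label{net}
|\mc Z_k|\le(5eN/k)^k,\qquad\sup_{z\in\mc K_k}\|z\|\le4\max_{z\in\mc Z_k}\|z\|.
\end{equation}
One factor $2$ comes from the net. The other comes from cutting $z\in\mc K_k$, in order of decreasing magnitude, into $k$-sparse pieces whose $l_2$ norms sum to at most $2$.

\section{Incoherence Analysis}\label{inc}

\subsection{Assumptions for Incoherence Analysis}

In this section we fix $\kappa,a\ge1$ and assume:
\begin{itemize}
\item $F$ is real and orthonormal, with $|F_{ij}|\le\kappa/\sqrt N$. The same then holds for $F^T$.
\item $0<\delta\le1/2$ and $\log(1/\delta)\le aN^{1/27}$.
\end{itemize}
The constants $C,C_0,C_1$ depend only on $\kappa$ and $a$, and $C$ may change from line to line. Since $\log N\le27N^{1/27}$, we may divide $\delta$ by a constant multiple of $N$ at the cost of changing the constants.

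For an integer $1\le p\le N$, put $\rho=p/N$ and $\ell=\log(e/\rho)$, and define a norm by
\[
\|v\|_*^2=\min_{v=f+g}\big(\sqrt p\,\|f\|_4^2+\|g\|_2^2\big).
\]
The definition and H\"older's inequality give
\begin{equation}\label{compare}
\|v\|_{[p]}/\sqrt2\le\|v\|_*\le\min\big(\|v\|_2,\ p^{1/4}\|v\|_4\big).
\end{equation}

\subsection{Spreading of Sparse Signals}

The first theorem says that three transforms spread out all sparse signals, with no logarithmic loss.

\begin{thm}\label{spread}
Let $R,R'$ be independent local randomizers and let $1\le p\le N$. With probability at least $1-\delta$,
\[
\sup_{z\in\mc K_p}\|FR'FRFz\|_*\le C\rho^{1/4}.
\]
\end{thm}

The proof uses five lemmas. The first two are standard estimates. The third controls the entries of $Fz$ up to amplitude $\rho^{-4}/\sqrt N$, which is enough when $p\le N^{8/9}$. The last two handle the higher amplitudes, where a loss for each dyadic level could not be afforded.

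\begin{lem}[One randomizer]\label{one}
For all $u,v\in\R^N$,
\begin{equation}\label{smooth}
\|v+u\|_*^2+\|v-u\|_*^2\le2\|v\|_*^2+6\|u\|_*^2 .
\end{equation}
For a fixed vector $v$ and a fixed matrix $V$ with columns $V_j$,
\begin{equation}\label{type}
\E\|VRv\|_*^2\le3\|v\|_2^2\max_j\|V_j\|_*^2 .
\end{equation}
For fixed $v$ and $h>0$, each of the following fails with probability at most $e^{-h}$:
\begin{align}
\|FRv\|_*&\le C\rho^{1/4}\|v\|_2+\sqrt{8h}\,\|v\|_\infty,\label{dev4}\\
\|FRv\|_{[p]}&\le C\rho^{1/3}\|v\|_2+\sqrt{8h}\,\|v\|_\infty.\label{dev6}
\end{align}
\end{lem}

\begin{proof}
We have
\[
\Big(\frac{\|v+u\|_4^2+\|v-u\|_4^2}2\Big)^2\le\sum_i(v_i^4+6v_i^2u_i^2+u_i^4)\le(\|v\|_4^2+3\|u\|_4^2)^2 .
\]
So the $l_4$ norm satisfies \eqref{smooth}, and the $l_2$ norm does by the parallelogram law. Adding and subtracting optimal decompositions of $v$ and $u$ proves \eqref{smooth} for $\|\cdot\|_*$. Averaging over one sign at a time gives \eqref{type}.

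The columns of $F$ satisfy $\|F_j\|_4^4\le\kappa^2/N$, so $\E\|FRv\|_*\le C\rho^{1/4}\|v\|_2$. Each entry of $FRv$ has sixth moment at most $C\|v\|_2^6/N^3$ by Hoeffding's inequality. Hence
\[
\E\|FRv\|_{[p]}\le p^{1/3}\,\E\|FRv\|_6\le C\rho^{1/3}\|v\|_2 .
\]
Both norms of $FRv$ are convex and $\|v\|_\infty$-Lipschitz in the diagonal of $R$. Convex concentration completes the proof.
\end{proof}

\begin{lem}[Covering numbers]\label{cover}
For $0<\gamma\le1$ and $\eta,t>0$,
\begin{align}
H(\sqrt{\gamma N}\,\mc B_1,\ \eta\mc B_2)&\le C\gamma N\eta^{-2}\log(e+\eta^2/\gamma),\label{cov2}\\
H(\sqrt{\gamma N}\,F\mc B_1,\ \eta\mc B_2+t\mc I)&\le C\gamma Nt^{-2}\log(e+t/\eta)\log(e+t^2/\gamma).\label{covinf}
\end{align}
\end{lem}

\begin{proof}
We use Maurey's empirical method. A point $z\in\sqrt{\gamma N}\,\mc B_1$ is the mean of a random vertex of this polytope. The average $Z$ of $m$ independent copies lies in a set that does not depend on $z$ and has at most $\binom{2N+m}m\le(e+2eN/m)^m$ elements.

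For \eqref{cov2}, one translate suffices if $\eta^2\ge\gamma N$. Otherwise $m=\lceil\gamma N/\eta^2\rceil$ gives $\E\|Z-z\|_2^2\le\eta^2$, so some value of $Z$ is within $\eta$ of $z$.

For \eqref{covinf}, put $\sigma=\kappa\sqrt\gamma$ and $\tau=t/\sqrt N$. One translate suffices if $\tau\ge\sigma$. Otherwise let $\Lambda=\log(e+2t^2/\eta^2)$ and $m=\lceil2\Lambda\sigma^2/\tau^2\rceil$. By Hoeffding's inequality, an entry of $F(Z-z)$ exceeds $u$ in magnitude with probability at most $2e^{-mu^2/(2\sigma^2)}$. Therefore
\[
\E\dist(F(Z-z),t\mc I)^2\le N\int_\tau^\infty4u\,e^{-mu^2/(2\sigma^2)}\,du\le2t^2e^{-\Lambda}\le\eta^2 .
\]
Thus $Fz\in FZ+\eta\mc B_2+t\mc I$ for some value of $Z$. In both cases, counting the values of $Z$ gives the claim.
\end{proof}

\begin{lem}[Moderate amplitudes]\label{moderate}
There are a deterministic set $\mc N\subset\mc B_2$ with $\log|\mc N|\le CN\rho^8$ and a deterministic map $\nu:\mc K_p\to\mc N$ such that, with probability at least $1-\delta$,
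\[
\sup_{z\in\mc K_p}\|FR(Fz-\nu(z))\|_{[p]}\le C\rho^{1/3}\ell .
\]
If $\rho\le N^{-1/9}$, one can take $\mc N=\{0\}$.
\end{lem}

\begin{proof}
Let $t_j=2^j\rho$, and let $J\ge0$ be the least integer with $t_J\ge\min(\rho^{-4},\sqrt p)$. Then $J\le C\ell$ and $t_J\le2\rho^{-4}$. Put $\mc P_j=\rho\mc B_2+t_j\mc I$. By \eqref{covinf}, for $0\le j\le J$ there is a set $\mc N_j\subset\mc B_2$ with
\[
F\mc K_p\subset\mc N_j+2\kappa\mc P_j,\qquad\log|\mc N_j|\le C\rho\ell^2Nt_j^{-2}.
\]
If $\rho\le N^{-1/9}$, then $t_J\ge\sqrt p$ and $F\mc K_p\subset\kappa t_J\mc I$, so we take $\mc N_J=\{0\}$. Otherwise $t_J\ge\rho^{-4}$, so $\log|\mc N_J|\le CN\rho^9\ell^2\le CN\rho^8$. For each $z$ choose $\nu_j\in\mc N_j$ with $Fz-\nu_j\in2\kappa\mc P_j$. Set $\mc N=\mc N_J$ and $\nu(z)=\nu_J$.

For $j<J$ we have $\nu_j-\nu_{j+1}\in4\kappa\rho\mc B_2+6\kappa t_j\mc I$. Also $\|Fz-\nu_0\|_2\le4\kappa\rho$. Hence the vectors $u_j=\clip_{6\kappa t_j}(\nu_j-\nu_{j+1})$ satisfy $\|u_j\|_2\le2$ and
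\begin{equation}\label{telescope}
\Big\|Fz-\nu(z)-\sum_{j<J}u_j\Big\|_2\le4\kappa\rho(J+1).
\end{equation}
Put $h_j=\rho^{2/3}Nt_j^{-2}$. As $z$ varies, $u_j$ takes at most $|\mc N_j||\mc N_{j+1}|\le e^{C_1h_j}$ values. Apply \eqref{dev6} to each value with $h=C_0h_j$. This gives $\|FRu_j\|_{[p]}\le C\rho^{1/3}$ for all $z$ and $j$, except with probability $\sum_{j<J}e^{-(C_0-C_1)h_j}$. By minimality of $J$,
\[
h_j\ge4^{J-1-j}\max(N\rho^{26/3},\rho^{-1/3})\ge4^{J-1-j}N^{1/27}.
\]
So the failure probability is at most $\delta$ when $C_0$ is large. Now sum over $j$ and use \eqref{telescope}.
\end{proof}

For the rest of this subsection, $r,s,t$ denote powers of two, and sums over them are dyadic. Let $s_*$ be the least power of two with $s_*\ge N^{1/18}$, and put
\[
\mc Q_s=s^{-1}\mc B_2+s^6\mc I .
\]

\begin{dfn}
Let $1\le r<s_*$. A set $\mc W$ is \emph{$r$-thin} with constant $L\ge1$ if
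\begin{itemize}
\item[(a)] $\mc W\subset L\mc B_2\cap L\mc Q_{s_*}$;
\item[(b)] $H(\mc W,L\mc Q_s)\le LNs^{-16}$ for $r<s<s_*$;
\item[(c)] $H(\mc W,Lr^{-1}\mc B_2)\le LNr^{-16}$.
\end{itemize}
\end{dfn}

At amplitude $s^6/\sqrt N$, inequality \eqref{dev4} permits a union bound over about $\exp(Ns^{-12})$ vectors. The entropy of a thin set is smaller by a power of $s$, which makes the errors summable over all amplitudes.

\begin{lem}[Thin sets are spread]\label{thin}
If $\mc W$ is a fixed $r$-thin set with constant $L$, then with probability at least $1-\delta$,
\[
\sup_{w\in\mc W}\|FRw\|_*\le C(\rho^{1/4}+1/r).
\]
In this lemma the constants may also depend on $L$.
\end{lem}

\begin{proof}
\emph{Step 1 (Disjoint layers).} Divide $\mc W$ by $2L$. We then have sets $\mc N_s\subset\mc B_2$ for $r\le s\le s_*$, with $\log|\mc N_s|\le LNs^{-16}$ and $\mc N_{s_*}=\{0\}$, such that each $w\in\mc W$ has approximations $\nu_s\in\mc N_s$ with
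\[
\|w-\nu_r\|_2\le1/r,\qquad w-\nu_s\in\mc Q_s\quad(s>r).
\]
Put $E_r=\{1,\dots,N\}$ and $E_s=\{i:|\nu_s(i)|>s^7/\sqrt N\}$ for $s>r$. For $s>r$ we have $|E_s|\le Ns^{-14}$. It follows that $\|(w-\nu_s)_{E_s}\|_2\le2/s$ for every $s$.

The sets $S_s=E_s\setminus\bigcup_{t>s}E_t$, for $r\le s<s_*$, partition the coordinates. On $S_s$ the entries of $\nu_{2s}$ have magnitude at most $(2s)^7/\sqrt N$. Hence $\dist(w_{S_s},256s^7\mc I)\le1/(2s)$. Define
\[
w_s=\clip_{256s^7}\big((\nu_s)_{S_s}\big).
\]
Since clipping is $1$-Lipschitz, $\|w_{S_s}-w_s\|_2\le3/s$. The vectors $w_s$ have disjoint supports, so
\begin{equation}\label{layers}
\Big\|w-\sum_sw_s\Big\|_2\le\frac6r,\qquad\sum_s\|w_s\|_2^2\le49 .
\end{equation}

\emph{Step 2 (A union bound at each level).} The pair $(w_s,\sum_{t>s}w_t)$ is determined by $(\nu_t)_{t\ge s}$. It therefore ranges over a deterministic family of at most $\exp(2LNs^{-16})$ pairs. Fix one pair, and put
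\[
u_s=FRw_s,\qquad v_s=FR\sum_{t>s}w_t,\qquad h=C_0Ns^{-16}.
\]
Then $\sqrt h\,\|w_s\|_\infty\le C/s$. By \eqref{dev4}, except with probability $e^{-h}$,
\begin{equation}\label{small}
\|u_s\|_*\le C\rho^{1/4}\|w_s\|_2+C/s .
\end{equation}
Next condition on the signs outside the support of $w_s$. They determine $v_s$. Choose $\phi$ with $\langle\phi,v_s\rangle=\|v_s\|_*$ and $\langle\phi,\cdot\rangle\le\|\cdot\|_*$. By \eqref{compare}, $\|\phi\|_2\le1$. Thus $\langle\phi,u_s\rangle$ is a weighted sum of independent signs whose weights have $l_2$ norm at most $\|w_s\|_\infty$. By Hoeffding's inequality, except with probability $e^{-h}$,
\begin{equation}\label{orth}
\|v_s-u_s\|_*\ge\langle\phi,v_s-u_s\rangle\ge\|v_s\|_*-C/s .
\end{equation}
So \eqref{small} and \eqref{orth} hold for all levels and pairs, except with probability $\sum_s2\exp(-(C_0-2L)Ns^{-16})$. The numbers $Ns^{-16}$ with $s<s_*$ form a geometric progression, and all exceed $N^{1/9}$. The sum is therefore at most $\delta$ when $C_0$ is large.

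\emph{Step 3 (Summing the layers).} From \eqref{orth} we get $\|v_s-u_s\|_*^2\ge\|v_s\|_*^2-C\|v_s\|_*/s$. Since $v_{s/2}=v_s+u_s$, inequality \eqref{smooth} yields
\[
\|v_{s/2}\|_*^2\le\|v_s\|_*^2+\frac Cs\|v_s\|_*+6\|u_s\|_*^2 .
\]
Let $m$ be the maximum of $\|v_s\|_*$ over $r/2\le s\le s_*/2$. Starting from $v_{s_*/2}=0$ and using \eqref{layers} and \eqref{small}, we obtain
\[
m^2\le Cm/r+C(\rho^{1/2}+r^{-2}).
\]
Hence $m\le C(\rho^{1/4}+1/r)$. Finally, $\|FRw\|_*\le\|v_{r/2}\|_*+6/r$.
\end{proof}

The last lemma is deterministic and is the main new ingredient. It shows that every vector either correlates with one fixed thin set, or has its transform near a second fixed set of small entropy at all high amplitudes.

\begin{lem}[Dichotomy]\label{dichotomy}
Let $r\ge1$ and $r^2<s_*$. There are sets $\mc W_1,\mc W_2$, depending only on $F$ and $r$, such that $\mc W_1$ is $r$-thin, $\mc W_2$ satisfies (a) and (b) with $r^2$ in place of $r$, both with constant $C$, and
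\begin{equation}\label{dual}
\dist(Fb,\mc W_2)\le\sup_{w\in\mc W_1}|\langle w,b\rangle|\qquad\text{for all }b\in\mc B_2 .
\end{equation}
\end{lem}

\begin{proof}
For $r^2\le s\le s_*$ define
\[
\mc G_s=\mc B_2\cap s^{-3}\sqrt N\,\mc B_1,\qquad\mc C_s=F\mc G_s+\mc Q_s,\qquad\mc U_s=\clip_{s^3}\big(s^{-6}\sqrt N\,F^T\mc B_1\big).
\]
With $s$ in this range, put
\[
\mc C=\bigcap_s\mc C_s,\qquad\mc W_2=\mc B_2\cap\mc C,\qquad\mc W_1=2\mc B_2\cap\sum_s\mc U_s .
\]

\emph{The set $\mc W_2$.} Inequality \eqref{covinf} with $\gamma=s^{-6}$ gives
\[
H(\mc W_2,2\mc Q_s)\le H(F\mc G_s,\mc Q_s)\le CNs^{-18}\log^2(2s)\le CNs^{-16},
\]
which is (b). Since $\sqrt N\le s_*^9$, we have $F\mc G_{s_*}\subset\kappa s_*^{-3}\sqrt N\,\mc I\subset\kappa s_*^6\mc I$. This gives (a).

\emph{The set $\mc W_1$.} Property (a) follows from $\mc W_1\subset2s_*^3\mc I$. Clipping is $1$-Lipschitz, so \eqref{cov2} with $\gamma=s^{-12}$ gives
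\[
H(\mc U_s,s^{-1}\mc B_2)\le CNs^{-10}\log(2s)\le CNs^{-8}.
\]
Consequently, for every $t\ge r$,
\[
\sum_{s<t^2}\mc U_s\subset t^6\mc I,\qquad H\Big(\sum_{s\ge t^2}\mc U_s,\ 2t^{-2}\mc B_2\Big)\le CNt^{-16},
\]
where an empty sum is $\{0\}$. This proves (b). For $t=r$ the first sum is empty, which proves (c).

\emph{Proof of \eqref{dual}.} Write $\sigma_{\mc C}(d)=\max_{y\in\mc C}\langle d,y\rangle$ for the support function. Let $y$ be the Euclidean projection of $Fb$ onto the compact convex set $\mc C$. Since $0\in\mc C$, we have $\|y\|_2\le1$, so $y\in\mc W_2$. We may assume $y\ne Fb$. The unit vector $d=(Fb-y)/\|Fb-y\|_2$ satisfies
\begin{equation}\label{normal}
\sigma_{\mc C}(d)=\langle d,y\rangle\le1,\qquad\|Fb-y\|_2=\langle F^Td,b\rangle-\sigma_{\mc C}(d).
\end{equation}
The formula for the support function of an intersection gives a decomposition $d=\sum_sd_s$ with
\begin{equation}\label{support}
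\sigma_{\mc C}(d)=\sum_s\Big(\lambda_s+\frac{\|d_s\|_2}s+\frac{s^6}{\sqrt N}\|d_s\|_1\Big),\qquad\lambda_s=\sigma_{\mc G_s}(F^Td_s).
\end{equation}
In particular, $\|d_s\|_1\le s^{-6}\sqrt N$ and $\lambda_s\le1$. The same formula, applied to $\mc G_s$, gives $F^Td_s=f+g$ with
\[
\|f\|_2+s^{-3}\sqrt N\,\|g\|_\infty=\lambda_s .
\]
Thus $g\in s^3\mc I$. Hence the vector $\clip_{s^3}(F^Td_s)\in\mc U_s$ is within $\|f\|_2\le\lambda_s$ of $F^Td_s$. Let $w=\sum_s\clip_{s^3}(F^Td_s)$. By \eqref{support},
\[
\|F^Td-w\|_2\le\sum_s\lambda_s\le\sigma_{\mc C}(d)\le1 .
\]
So $w\in\mc W_1$, and \eqref{normal} gives $\|Fb-y\|_2\le\langle w,b\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{spread}]
By \eqref{net} it suffices to treat $z\in\mc Z_p$. We use at most four events, each failing with probability at most $\delta/4$. The first is the event of Lemma~\ref{moderate}. On it,
\begin{equation}\label{decomp}
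FRFz=g+FR\nu(z),\qquad\|g\|_2\le2,\qquad\|g\|_{[p]}\le C\rho^{1/3}\ell .
\end{equation}
Let $g=g'+g''$ be the $p$-splitting. Condition on $R$ and apply \eqref{dev4} to each $g''$, with the randomizer $R'$ and
\[
h=\log(4|\mc Z_p|/\delta)\le C(p\ell+N^{1/27})\le Cp\rho^{-1/8}.
\]
On this second event, for all $z\in\mc Z_p$,
\begin{equation}\label{gbound}
\|FR'g\|_*\le\|g'\|_2+C\rho^{1/4}+C\rho^{1/3-1/16}\ell\le C\rho^{1/4}.
\end{equation}
If $\rho\le N^{-1/9}$, then $\nu(z)=0$ and we are done.

Otherwise let $r$ be the largest power of two with $r\le\rho^{-1/4}$. Then $r^2<s_*$ and $1/r\le2\rho^{1/4}$. Take $\mc W_1,\mc W_2$ from Lemma~\ref{dichotomy}. The third event is that of Lemma~\ref{thin} for $F^T$, $R$ and $\mc W_1$. On it, since $z$ is a $p$-sparse unit vector,
\[
|\langle w,RFz\rangle|=|\langle F^TRw,z\rangle|\le\|F^TRw\|_{[p]}\le C\rho^{1/4}\qquad(w\in\mc W_1).
\]
Now \eqref{dual} gives $\dist(FRFz,\mc W_2)\le C\rho^{1/4}$. By \eqref{decomp}, we also have $\|g'\|_2\le C\rho^{1/4}$ and $\|g''\|_\infty\le C\rho^{1/4}/\sqrt p\le C_1r/\sqrt N$. Therefore
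\[
\dist(FR\nu(z),\mc W_3)\le C\rho^{1/4},\qquad\mc W_3=\mc W_2+(2\mc B_2\cap C_1r\mc I).
\]
The set $\mc W_3$ still satisfies (a) and (b) with $r^2$ in place of $r$.

For each distinct value $\nu$ of $\nu(z)$, $z\in\mc Z_p$, choose one point $y_\nu\in\mc W_3$ within $C\rho^{1/4}$ of $FR\nu$. These points form a set $\mc Y$ whose only random input is $R$, and
\[
\log|\mc Y|\le\log|\mc N|\le CN\rho^8\le CN(r^2)^{-16}.
\]
So $\mc Y$ also satisfies (c), and it is $r^2$-thin with constant $C$. The fourth event is that of Lemma~\ref{thin} for $F$, $R'$ and $\mc Y$, conditionally on $R$. It gives $\|FR'y_\nu\|_*\le C\rho^{1/4}$ for all $\nu$. Hence $\|FR'FR\nu(z)\|_*\le C\rho^{1/4}$ for all $z\in\mc Z_p$. Adding \eqref{gbound} completes the proof.
\end{proof}

\begin{rmk}
On the event of Theorem~\ref{spread}, every $p\times p$ submatrix of $FR'FRF$ has spectral norm at most $C(p/N)^{1/4}$. This uncertainty principle remains nontrivial when $p$ is a small fixed fraction of $N$.
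\end{rmk}

\subsection{Incoherence of the Cascade}

The matrix $A$ consists of two halves joined by $R_4$. One half spreads the signal and the other spreads a test vector. The two factors $\rho^{1/4}$ then multiply to the Gaussian rate $\rho^{1/2}$.

\begin{thm}\label{coherence}
Let $\mc X\subset\mc B_2$ be a fixed nonempty finite set and let $q=\log(|\mc X|/\delta)$. With probability at least $1-\delta$,
\[
\|Ax\|_{[k]}^2\le\frac CN\Big(k\log\frac{eN}k+q\Big)\qquad\text{for all }x\in\mc X,\ 1\le k\le N .
\]
\end{thm}

\begin{proof}
Fix $k$ and put $p=\lceil q+k\log(5eN/k)\rceil$. The bound is trivial if $p>N$, so assume $p\le N$. Write
\[
A=W^TR_4VR_1,\qquad V=FR_3FR_2F,\qquad W=F^TR_5F^TR_6F^T .
\]
By Theorem~\ref{spread}, except with probability $\delta/(2N)$, both $\|Vz\|_*$ and $\|Wz\|_*$ are at most $\beta=C\rho^{1/4}$ for all $z\in\mc K_p$. Condition on such $V$ and $W$.

\emph{Step 1 (The signal).} Let $x=x'+x''$ be the $p$-splitting of $x\in\mc X$. Since $R_1x'\in\mc K_p$, we have $\|VR_1x'\|_*\le\beta$. The coordinate vectors lie in $\mc K_p$, so \eqref{type} gives $\E\|VR_1x''\|_*\le2\beta$. If $\|\theta\|_2\le1$, then
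\[
\|\diag(\theta)x''\|_2\le1/\sqrt p,\qquad\|\diag(\theta)x''\|_1\le1,
\]
so $\sqrt p\,\diag(\theta)x''\in\mc K_p$. The seminorm $\theta\mapsto\|V\diag(\theta)x''\|_*$ is therefore $(\beta/\sqrt p)$-Lipschitz. By convex concentration, $\|VR_1x\|_*\le\beta_1:=7\beta$, except with probability $e^{-2p}$.

\emph{Step 2 (Joining the halves).} Condition also on such an $R_1$. Fix $z\in\mc Z_k$, and put $u=Wz$ and $v=VR_1x$. Take decompositions $u=f+g$ and $v=\tilde f+\tilde g$ that attain $\|u\|_*$ and $\|v\|_*$. Let $S$ be the set of coordinates where $|g_i|$ or $|\tilde g_i|$ exceeds $\beta_1/\sqrt p$. Then $|S|\le2p$, and
\[
\|u_S\|_2\le(2p)^{1/4}\|f\|_4+\|g\|_2\le3\beta_1,\qquad\|u_{S^c}\|_4\le\|f\|_4+\|g_{S^c}\|_4\le2\beta_1p^{-1/4}.
\]
The same bounds hold for $v$. In the sum $\langle z,Ax\rangle=\sum_i(R_4)_{ii}u_iv_i$, the set $S$ contributes at most $9\beta_1^2$ in magnitude. The other weights have $l_2$ norm at most $4\beta_1^2/\sqrt p$. By Hoeffding's inequality, except with probability $2e^{-2p}$,
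\[
|\langle z,Ax\rangle|\le17\beta_1^2\le C\sqrt{p/N}.
\]

The probability that either step fails for some $x$ and $z$ is at most $3|\mc X||\mc Z_k|e^{-2p}\le3\delta(5e)^{-k}$. Outside this event, \eqref{net} gives $\|Ax\|_{[k]}\le C\sqrt{p/N}$. Summed over $k$, the failure probabilities total at most $\delta/2+3\delta/(5e-1)<\delta$.
\end{proof}

\begin{rmk}
Taking $k=1$ and the columns of $\Psi$ as $\mc X$ gives a mutual coherence of order $\sqrt{\log(N/\delta)/N}$, as in \cite[Theorem III.3]{DGNT}. The gain is that the costs of $k$ and $q$ add. A bound on individual entries would multiply them.
\end{rmk}

\section{Compressive Sampling Performance Analysis}\label{perf}

\subsection{Assumptions for Performance Analysis}

Let $\Phi$ be given by \eqref{cascade}. We now let $F$ be block diagonal, with $N/B$ real orthonormal blocks of size $B$ whose entries are at most $\kappa/\sqrt B$ in magnitude. The dense case is $B=N$. We assume
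\begin{equation}\label{range}
0<\delta\le\frac12,\qquad\log\frac N{B\delta}\le aB^{1/27}.
\end{equation}
For dense $F$, this allows any fixed $\delta$, any fixed negative power of $N$, and $\delta=\exp(-N^{1/27})$. Constants still depend only on $\kappa$ and $a$. We put $M_0=MB/N\le B$. No random model is imposed on the signal.

\subsection{Theoretical Results}

\begin{thm}\label{finite}
Let $\mc X$ be a fixed nonempty finite set of unit vectors and let $q=\log(|\mc X|N/(B\delta))$. With probability at least $1-\delta$,
\[
\max_{x\in\mc X}\big|\|\Phi x\|_2^2-1\big|\le C\Big(\sqrt{\frac q{M_0}}+\frac q{M_0}\Big).
\]
\end{thm}

\begin{proof}
The matrix $A$ is block diagonal, and each block is a cascade in dimension $B$. Let $x^{(l)}$ be the $l$th block of $x$. In each block, apply Theorem~\ref{coherence} to the nonzero vectors $x^{(l)}$, normalized, with failure probability $\delta B/(2N)$. Condition on all these events.

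The function $k\log(eB/k)$ increases on $[1,B]$. Let $k_0$ be the number of integers in $[1,B]$ at which it is at most $q$. Write $Ax=v'+v''$, where $v'$ consists of the $k_0$ largest entries of each block. Then $\|v'\|_2^2\le Cq/B$. For $k>k_0$, the square of the $k$th largest entry of block $l$ is at most
\[
\frac1k\|(Ax)^{(l)}\|_{[k]}^2\le\frac{C_1}B\|x^{(l)}\|_2^2\log\frac{eB}k .
\]
Let $Y=N(v''_i)^2$, with $i$ uniform in $\{1,\dots,N\}$. Then $\E Y=1-\|v'\|_2^2$. For integers $m\ge2$ we have $\sum_l\|x^{(l)}\|_2^{2m}\le1$ and
\[
\frac1B\sum_{k=1}^B\log^m\frac{eB}k\le\int_0^1\log^m\frac eu\,du\le e\,m! .
\]
Therefore $\E Y^m\le e\,m!\,C_1^m(N/B)^{m-1}$. Apply Bernstein's inequality with $h=\log(4|\mc X|/\delta)\le3q$. Except with probability $\delta/2$, for all $x\in\mc X$,
\[
\Big|\frac NM\|Dv''\|_2^2-\E Y\Big|\le C\Big(\sqrt{\frac q{M_0}}+\frac q{M_0}\Big).
\]
The supports of $v'$ and $v''$ are disjoint, so $\|\Phi x\|_2^2=\frac NM\|Dv'\|_2^2+\frac NM\|Dv''\|_2^2$. Both $\frac NM\|Dv'\|_2^2$ and $1-\E Y$ lie in $[0,Cq/M_0]$, and the claim follows.
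\end{proof}

\begin{rmk}
For a dense WHT or DCT, this is a Johnson--Lindenstrauss transform of $n$ points into $\mc O(\varepsilon^{-2}\log(n/\delta))$ dimensions. It runs in time $\mc O(N\log N)$ for all $n$ and $\varepsilon$. Here and below, if the required $M$ exceeds $N$, taking $M=N$ gives an exact isometry.
\end{rmk}

Generic chaining extends the bound to arbitrary sets.

\begin{thm}\label{width}
Let $\mc T$ be a fixed nonempty set of unit vectors and let $0<\varepsilon<1$. If
\[
M\ge C\,\frac NB\,\varepsilon^{-2}\Big(\omega(\mc T)^2+\log\frac N{B\delta}\Big),
\]
then with probability at least $1-\delta$, we have $|\|\Phi x\|_2^2-1|\le\varepsilon$ for all $x\in\mc T$.
\end{thm}

\begin{proof}
Put $q=\omega(\mc T)^2+\log(N/(B\delta))$. Take the sets $\mc T_j\subset\mc T$ of the majorizing measure theorem, and let $x_j$ be a point of $\mc T_j$ nearest to $x\in\mc T$. Then $x_j\to x$ and
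\begin{equation}\label{chain}
\sum_{j\ge1}2^{j/2}\|x_j-x_{j-1}\|_2\le C\omega(\mc T).
\end{equation}
Let $j_0\ge0$ be the least integer with $2^{j_0}\ge q$, and let $j_1$ be the largest integer with $2^{j_1}\le M_0$. Since $2^{j_0}\le2q\le M_0$, we have $j_0\le j_1$.

The vectors $u=x_j-x_{j-1}$ and $v=x_j+x_{j-1}$ are orthogonal. Denote their normalizations by $\hat u$ and $\hat v$. For $j>j_0$, let $\mc X_j$ consist of those unit vectors $\hat u$ and $(\hat u\pm\hat v)/\sqrt2$ that are defined, as $x$ ranges over $\mc T$. Put $\mc X_{j_0}=\mc T_{j_0}$.

For each $j\ge j_0$ with $2^j\le B$ and $\mc X_j\ne\emptyset$, apply Theorem~\ref{finite} with $\delta_j=2^{j_0-j-1}\delta$. Since $\delta_j\ge\delta/(2B)$, condition \eqref{range} holds with $a+28$ in place of $a$. Also $\log(|\mc X_j|N/(B\delta_j))\le C2^j$. Thus, with probability at least $1-\delta$, for every $x\in\mc T$,
\begin{align*}
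\big|\|\Phi x_{j_0}\|_2^2-1\big|&\le C\sqrt{q/M_0},\\
\big|\|\Phi x_j\|_2^2-\|\Phi x_{j-1}\|_2^2\big|&\le C\sqrt{2^j/M_0}\,\|x_j-x_{j-1}\|_2&&(j_0<j\le j_1),\\
\|\Phi(x_j-x_{j-1})\|_2&\le C\sqrt{2^j/M_0}\,\|x_j-x_{j-1}\|_2&&(j>j_1).
\end{align*}
The second line follows by polarization, since its left side is $|\langle\Phi u,\Phi v\rangle|$. For $2^j>B$ the third line is deterministic, because $\Phi$ has spectral norm $\sqrt{B/M_0}$. Summing with \eqref{chain} shows that both $|\|\Phi x_{j_1}\|_2^2-1|$ and $\|\Phi(x-x_{j_1})\|_2$ are at most $C\sqrt{q/M_0}$. The assumption on $M$ completes the proof.
\end{proof}

\begin{thm}\label{recovery}
Let $\Psi$ be any fixed orthonormal basis, $1\le K\le N/2$ and $0<\varepsilon\le1/3$. If
\[
M\ge C\,\frac NB\,\varepsilon^{-2}\Big(K\log\frac{eN}K+\log\frac1\delta\Big),
\]
then with probability at least $1-\delta$, the matrix $\Phi\Psi$ has the RIP of order $2K$ and level $\varepsilon$. On this event, for every $\alpha\in\R^N$ and every noise vector of norm at most $\eta$, each solution of \eqref{decoder} satisfies
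\[
\|\widehat\alpha-\alpha\|_2\le C\,\frac{\|\alpha-\alpha_K\|_1}{\sqrt K}+C\eta,
\]
where $\alpha_K$ is a best $K$-term approximation of $\alpha$. In particular, all $K$-sparse signals are recovered exactly from noiseless measurements.
\end{thm}

\begin{proof}
Let $\mc T$ be the image under $\Psi$ of the $2K$-sparse unit vectors. Rotation invariance, \eqref{net} and the usual bound on a maximum of Gaussian variables give
\[
\omega(\mc T)^2\le32\log(2|\mc Z_{2K}|)\le CK\log(eN/K).
\]
Also $\log(N/B)\le K\log(eN/K)$. Theorem~\ref{width} now gives the RIP, and the recovery theorem in the Appendix gives the error bound.
\end{proof}

\begin{rmk}
For dense $F$, $\varepsilon=1/3$ and $\delta=1/N$, the number of measurements is $\mc O(K\log(eN/K))$. This order is optimal among all sensing matrices \cite{FPRU}.
\end{rmk}

\begin{rmk}
Theorem~\ref{width} needs some restriction on $\delta$. Let $F$ be the dense WHT, $N=4^m\ge16$ and $M\le N/2$. Let $x$ be the normalized indicator of an $m$-dimensional subspace of $\mathbb F_2^{2m}$. Then $Fx$ has the same form. With probability $2^{-6\sqrt N}$, every sign met by the signal is $+1$, and $Ax=x$. The subsampling then misses its support with probability at least $4^{-\sqrt N}$. So $\Phi x=0$ with probability at least $2^{-8\sqrt N}$. We do not claim that the exponent $1/27$ is sharp.
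\end{rmk}

\section{Discussion and Conclusion}\label{disc}

\subsection{Complexity Discussion}

The cascade is described by $6N$ signs and the set of retained coordinates. With WHT or DCT blocks, a product with $\Phi$ or $\Phi^T$ takes $\mc O(N\log(2B))$ operations, about six times the cost of a single SRM. Each block is processed separately. Table~\ref{tab} compares the guarantees for dense transforms.

\begin{table}[h]
\centering
\caption{Sufficient measurements, up to constants, at fixed accuracy and failure probability}\label{tab}
\begin{tabular}{|l|l|l|l|}
\hline
Matrix & Measurements & Operations & Scope\\
\hline
Gaussian & $K\log(eN/K)$ & $MN$ & uniform, all $K$\\
SRM \cite{DGNT} & $K\log N$ & $N\log N$ & one signal with random signs, $K\gtrsim\log N$\\
Subsampled WHT \cite{BIK} & $K\log(2K)\log(eN/K)$ & $N\log N$ & uniform, all $K$, $\Psi=I$\\
Transforms of \cite{AR,JPSSS} & $K\log N$ & $N\log N$ & uniform, $K$ up to about $\sqrt N$\\
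Three WHT stages \cite{SX} & $K\log(eN/K)\log^4\big(eK\log(eN/K)\big)$ & $N\log N$ & uniform, all $K$\\
Cascaded SRM & $K\log(eN/K)$ & $N\log N$ & uniform, all $K$, any fixed $\Psi$\\
\hline
\end{tabular}
\end{table}

These are statements about orders of growth. The constants have not been optimized, and we report no experiments. The proofs cover real transforms and sign randomizers, but not the permutation randomizer also considered in \cite{DGNT}. Condition \eqref{range} excludes very small blocks and very small failure probabilities.

\subsection{Relationship with Other Related Works}

Repeating randomized transforms is an established idea. Ailon and Liberty \cite{AL1} used it, with convex concentration, to control an $l_4$ norm. Ailon and Rauhut \cite{AR} used it to obtain the RIP below $K\approx\sqrt N$. Yang \cite{Yang} proved that two WHT stages embed a fixed subspace in the optimal dimension with probability $0.99$. That result does not give the RIP, which involves $\binom NK$ subspaces at once. The closest work is that of Sun and Xu \cite{SX}. They also pass from a bilinear estimate to the large coordinates by a net, and treat the small coordinates by sampling. Theorem~\ref{width} answers their Question I affirmatively.

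Several other steps follow known methods. Maurey's argument was applied to the RIP in \cite{RV}. The telescoping over amplitudes in Lemma~\ref{moderate} follows \cite{Bourgain,HR}, and related estimates for random convolutions appear in \cite{KMR,MRW}. Counting amplitude levels from the largest downwards is also used in \cite{BIK}. In Theorem~\ref{coherence}, Step 1 is a form of the passage from sparse to arbitrary vectors in \cite{AL2,KW}, and Step 2 splits a sum of signs as in \cite{MS}. The chaining in Theorem~\ref{width} follows \cite{KM,ORS}.

The new ingredients are Lemma~\ref{dichotomy}, its combination with Lemma~\ref{thin} to reach sparsity proportional to $N$, and the multiplication of two spreading estimates across the middle randomizer. With them, six stages match a Gaussian matrix up to constants. Sun and Xu proved that two WHT stages cannot satisfy Theorem~\ref{width}. Whether three, four or five stages suffice remains open.

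\appendices
\section{Concentration Inequalities}

\noindent\textbf{Hoeffding's Inequality} \cite{Hoeffding}. If $X_i$ are independent with $|X_i|\le c_i$, then $\sum_i(X_i-\E X_i)\le\sqrt{2h}\,\|c\|_2$ with probability at least $1-e^{-h}$.

\medskip\noindent\textbf{Convex Concentration} (Talagrand, Ledoux; see \cite[Theorem 6.10]{BLM}). If $f:\R^N\to\R$ is convex and $L$-Lipschitz, and $\xi$ has independent uniform $\pm1$ entries, then $f(\xi)\le\E f(\xi)+\sqrt{8h}\,L$ with probability at least $1-e^{-h}$.

\medskip\noindent\textbf{Bernstein's Inequality.} Let $Y$ be uniform on a finite list of numbers, with $\E|Y|^m\le\frac12m!\,\sigma^2b^{m-2}$ for all integers $m\ge2$. The average $\bar Y$ of $M$ draws without replacement satisfies
\[
|\bar Y-\E Y|\le\sqrt{2\sigma^2h/M}+bh/M
\]
with probability at least $1-2e^{-h}$. The exponential moment bound for independent draws is \cite[Theorem 2.10]{BLM}. It carries over to draws without replacement by \cite[Theorem 4]{Hoeffding}.

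\section{Geometric Results}

\noindent\textbf{Support Function of an Intersection} \cite[Corollary 16.4.1]{Rock}. Let $\mc C_1,\dots,\mc C_m\subset\R^N$ be compact convex sets with $0$ in their interiors, and let $\mc C$ be their intersection. Every $d\in\R^N$ has a decomposition $d=\sum_id_i$ with $\sigma_{\mc C}(d)=\sum_i\sigma_{\mc C_i}(d_i)$.

\medskip\noindent\textbf{Majorizing Measure Theorem} \cite{Talagrand}. Every nonempty bounded $\mc T\subset\R^N$ has nonempty subsets $\mc T_j$ with $|\mc T_j|\le2^{2^j}$ such that
\[
\sup_{x\in\mc T}\sum_{j\ge0}2^{j/2}\dist(x,\mc T_j)\le C\omega(\mc T),
\]
where $C$ is absolute.

\medskip\noindent\textbf{Recovery Theorem} \cite{Candes}. If $\Phi\Psi$ has the RIP of order $2K$ and level $1/3$, and $\|y-\Phi\Psi\alpha\|_2\le\eta$, then every solution of \eqref{decoder} satisfies $\|\widehat\alpha-\alpha\|_2\le CK^{-1/2}\|\alpha-\alpha_K\|_1+C\eta$, where $C$ is absolute.

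\end{document}
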